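\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath,amsthm}
\title[Irreducible 4-manifolds with free fundamental group]{Irreducible 4-manifolds with free fundamental group\\and bounded Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\begin{abstract}
We construct irreducible smooth $4$-manifolds with free fundamental group, Euler characteristic $e=8$ and signature $\sigma\to-\infty$. Hence neither the inequality $e\geq\frac32|\sigma|$ nor any weaker linear bound holds for irreducible $4$-manifolds with free fundamental group. For every $k\geq1$ we obtain examples whose group has rank $k$ and for which $2e+3\sigma=-2k$. The manifolds come from elliptic surfaces by removing $(-2)$-spheres and gluing the boundary components in pairs. Their irreducibility is detected by a mod $2$ instanton invariant.
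\end{abstract}

\maketitle

\section{Introduction}
A closed smooth $4$-manifold is called irreducible if each of its smooth connected sum decompositions has a homotopy sphere as a summand. Little is known about the possible Euler characteristics $e$ and signatures $\sigma$ of such manifolds. The standard examples are minimal symplectic $4$-manifolds with $b_2^+>1$, together with their torus surgeries. Gompf~\cite{G} realized every finitely presented group symplectically, Kotschick~\cite{Ko} derived irreducibility from minimality for residually finite groups, and Taubes~\cite{T} proved that these minimal manifolds satisfy $2e+3\sigma\geq0$. The recent constructions of Arabadji-Morgan~\cite{AM1}, \cite{AM2} for the group of order two also lie in this region. The $3/2$ conjecture, which is often stated for spin manifolds only, predicts that $e\geq\frac32|\sigma|$ for irreducible simply connected $4$-manifolds (cf.~\cite{Ki}, \cite{St}).

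Some condition on the fundamental group is needed here, as products of $S^2$ with surfaces of high genus show. Free groups are a natural class to consider. An oriented $4$-manifold with free fundamental group is stably the connected sum of a simply connected manifold and copies of $S^1\times S^3$ (cf.~\cite{KLT}). In rank one, Hambleton-Teichner~\cite{HT} proved that such a splitting exists topologically, without stabilizing, once $b_2-|\sigma|\geq6$. Fintushel-Stern~\cite{FS1} showed that it need not exist smoothly. However, every irreducible example with free fundamental group that we know of in the literature satisfies $e\geq\frac32|\sigma|$. This leads to the question: ``Does the $3/2$ inequality, or at least some linear inequality, hold for irreducible $4$-manifolds with free fundamental group?''

In this paper we answer both parts of the question negatively.
\begin{theorem}\label{thm:intro}
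$(1)$ For every $k\geq1$, there exists an irreducible closed oriented smooth $4$-manifold with $b_2^+>1$ and $2e+3\sigma=-2k$ whose fundamental group is free of rank $k$.\\
$(2)$ For every $n\geq2$, there exists an irreducible closed oriented smooth $4$-manifold with free fundamental group, $e=8$ and $\sigma=-2n-4$.\\
$(3)$ For every $n\geq2$, there exists an irreducible smooth $4$-manifold homeomorphic to $(S^1\times S^3)\#(2n-1)\CP^2\#(10n-3)\overline{\CP^2}$.
\end{theorem}
The theorem falls short of the $3/2$ conjecture itself. Our invariant depends on the loops in the manifold, and we make no claim about simply connected or spin manifolds.

The construction is a relative of the rational blowdown of Fintushel-Stern~\cite{FS3}: we replace neighborhoods of two $(-2)$-spheres by $\RP^3\times[0,1]$. The same gluing between two different $K3$ surfaces is an old candidate for an irreducible manifold (cf.~\cite{Ki}, \cite{St}). Each copy of $\RP^3$ contributes a circle of gluing parameters to an instanton moduli space. The idea of detecting such a circle by a mod $2$ class of degree one goes back to Donaldson~\cite{D1} and Fintushel-Stern~\cite{FS4}, and Sasahira~\cite{Sa} used it along lens spaces. They work with a single class, which comes from a Dirac operator. We instead glue a manifold to itself. Every gluing then creates a new loop, and holonomy around this loop detects the new circle. This is why there is no bound on the number of gluings.

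\section{Self-sums along $(-2)$-spheres}\label{sec:sum}
In this section we describe the operation and its effect on topology. We write $\Z_2$ for $\Z/2\Z$. On a closed $4$-manifold we identify $H_2$ with $H^2$, and we denote a surface and its class by the same letter.

Let $N$ be the disk bundle over $S^2$ with Euler number $-2$. Its boundary is $\RP^3$, and the inclusion induces an isomorphism $H_2(\RP^3;\Z_2)\to H_2(N;\Z_2)$. Thus a projective plane in $\partial N$ is homologous mod $2$ to the zero section. Note that the round $\RP^3$ has an orientation-reversing isometry.

Suppose that a closed oriented smooth $4$-manifold $X$ contains disjoint spheres $S_1,\dots,S_{2k}$ of square $-2$. Let $N_1,\dots,N_{2k}$ be disjoint tubular neighborhoods, and let $Q$ be the complement of their interiors. For $1\leq j\leq k$, glue $\partial N_{2j-1}$ to $\partial N_{2j}$ by an orientation-reversing isometry. We call the resulting closed oriented manifold $Z$ a \emph{self-sum} of $X$. Let $Y_j\subset Z$ be the $j$-th copy of $\RP^3$, and let $R_j$ be a projective plane in $Y_j$.

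\begin{lemma}\label{lem:top}
Suppose that $X$ and $Q$ are simply connected.\\
$(1)$ The group $\pi_1(Z)$ is free of rank $k$, and $\gamma\mapsto(\gamma\cdot Y_1,\dots,\gamma\cdot Y_k)$ is an isomorphism $H_1(Z;\Z_2)\to\Z_2^k$.\\
$(2)$ $e(Z)=e(X)-4k$, $\sigma(Z)=\sigma(X)+2k$ and $b_2^+(Z)=b_2^+(X)$.\\
$(3)$ The restriction $H^2(X;\Z_2)\to H^2(Q;\Z_2)$ is onto, and $S_1,\dots,S_{2k}$ form a basis of its kernel.\\
$(4)$ The classes $R_1,\dots,R_k$ form a basis of the kernel of $H^2(Z;\Z_2)\to H^2(Q;\Z_2)$. The image contains every class which is nonzero on all components of $\partial Q$.
\end{lemma}
\begin{proof}
Part (1) follows from van Kampen's theorem. For (2), note that $e(N)=2$ and $e(\RP^3)=0$. Moreover $H_2(Z;\mathbf{Q})\cong H_2(Q;\mathbf{Q})$ is the orthogonal complement of the spheres in $H_2(X;\mathbf{Q})$.

We use $\Z_2$ coefficients for the rest. Since $H^1(Q)=0$ and $H^i(X,Q)\cong\bigoplus_l H_{4-i}(N_l)$, the exact sequence of $(X,Q)$ gives (3). Now view $Z$ as the union of $Q$ and the products $Y_j\times[0,1]$. Then $H^2(Z,Q)\cong\bigoplus_jH_2(Y_j)$, which gives the first claim of (4). The second follows from the Mayer-Vietoris sequence, because $H^2(\RP^3)=\Z_2$.
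\end{proof}

\section{Construction}\label{sec:construction}
In this section we construct our manifolds. Let $E(n)$ $(n\geq2)$ be the simply connected relatively minimal elliptic surface with a section and with $e=12n$, and let $F$ be a regular fiber. Recall that $\sigma(E(n))=-8n$, $b_2^+(E(n))=2n-1$ and $w_2(E(n))=nF$ (see \cite{GS}).

\begin{proposition}\label{prop:spheres}
$E(n)$ contains $6n-3$ disjoint spheres of square $-2$ which miss $F$ and a section, and whose complement is simply connected.
\end{proposition}
\begin{proof}
Choose binary forms $g$ and $h$ of degrees $3$ and $2n-1$ such that $gh$ has simple roots. The minimal resolution of the Weierstrass model $y^2=x^3+gh^3$ over $\CP^1$ is a relatively minimal elliptic surface with a section. It has three cusp fibers and $2n-1$ fibers of type $I_0^*$, so it is a copy of $E(n)$.

A fibered neighborhood $U$ of an $I_0^*$ fiber is the minimal resolution of $(T^2\times D^2)/\pm1$ (see \cite[Chapter V]{BHPV}). It contains four disjoint exceptional spheres of square $-2$, and the section meets exactly one of them. We take the other three spheres from each $I_0^*$ fiber. Let $Q$ be the complement of these $6n-3$ spheres.

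The group $\pi_1(Q)$ is normally generated by their meridians. The complement in $U$ of all four exceptional spheres has fundamental group $\Z^2\rtimes\Z_2$. The subgroup $\Z^2$ comes from a regular fiber, and all four meridians lie in the other coset. One of the four spheres was not removed, so its meridian is trivial in $\pi_1(Q)$. Hence the other three meridians are homotopic in $Q$ to loops in a regular fiber. Such loops can be moved in $Q$ into a neighborhood of a cusp fiber, which is simply connected. Therefore $\pi_1(Q)=1$.
\end{proof}

\begin{definition}
For $n\geq2$ and $1\leq k\leq3n-2$, let $Z_{n,k}$ be a self-sum of $E(n)$ along $2k$ of the spheres in Proposition~\ref{prop:spheres}.
\end{definition}
The complement of these $2k$ spheres is still simply connected. Nothing below depends on which spheres we choose or on how we pair them.

\begin{proposition}\label{prop:homeo}
$(1)$ The group $\pi_1(Z_{n,k})$ is free of rank $k$, and
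\[
e(Z_{n,k})=12n-4k,\quad \sigma(Z_{n,k})=-8n+2k,\quad b_2^+(Z_{n,k})=2n-1.
\]
$(2)$ $Z_{n,1}$ is homeomorphic to $(S^1\times S^3)\#(2n-1)\CP^2\#(10n-3)\overline{\CP^2}$.
\end{proposition}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:top}. For $k=1$ we have $\pi_1=\Z$ and $b_2-|\sigma|=4n-2\geq6$. By \cite{HT}, $Z_{n,1}$ is then homeomorphic to the connected sum of $S^1\times S^3$ and a simply connected manifold. The latter has trivial Kirby-Siebenmann invariant, and its form is odd because $8\nmid\sigma$. Freedman's classification \cite{FQ} gives (2).
\end{proof}

\section{Instanton invariants}\label{sec:inv}
In this section we define a mod $2$ invariant, prove that it vanishes for connected sums, and recall the results needed to compute it. For the general theory of anti-self-dual (ASD) connections, see Donaldson-Kronheimer~\cite{DK} and Kronheimer-Mrowka~\cite[Section 2]{KM}. All our connections are $SO(3)$ connections, and we take them modulo all bundle isomorphisms.

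Let $M$ be a closed connected oriented smooth $4$-manifold whose fundamental group is free of rank $k\geq0$. Every $w\in H^2(M;\Z_2)$ has an integral lift, whose square modulo $4$ is the Pontryagin square $\cP(w)$. It satisfies
\[
\cP(w+x)=\cP(w)+\cP(x)+2(w\cdot x).
\]
The $SO(3)$ bundles $P$ over $M$ are classified by $w_2(P)$ and $p_1(P)$, subject to $p_1\equiv\cP(w_2)\pmod4$. The moduli space $\cM(P)$ of ASD connections has expected dimension
\begin{equation}\label{eq:dim}
d(P)=-2p_1(P)-3(1-k+b_2^+(M)).
\end{equation}
If $P$ carries an ASD connection, then $p_1(P)\leq0$, with equality only if the connection is flat.

\begin{lemma}\label{lem:generic}
Suppose that $w\neq0$ and $b_2^+(M)>0$. For a generic metric, all moduli spaces with $w_2=w$ are regular, and each of their connections has trivial stabilizer on every nonempty connected open set. If $b_2^+(M)>1$, the same holds for the parametrized moduli spaces over a generic path of metrics.
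\end{lemma}
\begin{proof}
There is no flat connection with $w_2=w$, since the second cohomology of a free group vanishes. By \cite[Section 2(i)]{KM}, a non-flat ASD connection either has trivial stabilizer on every nonempty connected open set, or has holonomy in $O(2)$. Connections of the first kind are regular for generic metrics and paths.

The curvature of a connection of the second kind is a nonzero ASD harmonic form with values in a flat real line bundle $\ell$, and it represents one of countably many classes. Such forms do not occur for a generic metric if $b_2^+(M;\ell)>0$, nor along a generic path if $b_2^+(M;\ell)>1$ (see \cite[Section 4.3]{DK}, \cite[Section 2(i)]{KM}). It thus suffices to show $b_2^+(M;\ell)=b_2^+(M)$ for nontrivial $\ell$. Twisting by $\ell$ does not change the index $b_0-b_1+b_2^+$. Since $\pi_1(M)$ is free, $b_0(M;\ell)=0$ and $b_1(M;\ell)=k-1$. The claim follows.
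\end{proof}

Now assume that $b_2^+(M)>1$ is odd. Let $w\neq0$ be a class with $\cP(w)\equiv p\pmod 4$, where
\[
p=k-\tfrac32(1+b_2^+(M)).
\]
Let $P_w$ be the bundle with $w_2=w$ and $p_1=p$. By \eqref{eq:dim}, $d(P_w)=k$.

Choose disjoint embedded loops $\gamma_1,\dots,\gamma_k$ in $M$, with disjoint closed tubular neighborhoods $\nu_1,\dots,\nu_k$. Let $\mathcal{B}_i^*$ be the space of gauge equivalence classes of connections over $\nu_i$ with trivial stabilizer. There is a universal $SO(3)$ bundle $\mathbb{P}$ over $\mathcal{B}_i^*\times\nu_i$, and we put
\[
u_i=w_2(\mathbb{P})/[\gamma_i]\in H^1(\mathcal{B}_i^*;\Z_2).
\]
Let $V_i$ be the zero set of a smooth section of the real line bundle with $w_1=u_i$. By Lemma~\ref{lem:generic}, ASD connections with $w_2=w$ restrict to points of $\mathcal{B}_i^*$, so we can intersect moduli spaces with $V_i$. As in \cite[Section 9.2]{DK}, we choose the sections so that all multiple intersections with all moduli spaces under consideration are transverse.

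\begin{lemma}\label{lem:invariant}
For a generic metric, the set $\cM(P_w)\cap V_1\cap\dots\cap V_k$ is finite. Its cardinality modulo $2$ is independent of the metric and of the sections.
\end{lemma}
\begin{proof}
Join two choices by a generic path. The parametrized intersection is a $1$-manifold, and it suffices to show that it is compact. Take an Uhlenbeck limit of a sequence in it, with bubbles of total charge $j$. The limiting connection lies in a parametrized moduli space of dimension $k-8j+1$. The bubble points meet at most $j$ of the sets $\nu_i$, so the limit lies in at least $k-j$ of the sets $V_i$. Transversality gives $k-8j+1\geq k-j$. Hence $j=0$.
\end{proof}

We denote this element of $\Z_2$ by $q_M(w;\gamma_1,\dots,\gamma_k)$. If $\cM(P_w)$ is compact, then it equals $\langle u_1\cdots u_k,[\cM(P_w)]\rangle$.

The next proposition adapts the dimension count in Donaldson's connected sum theorem \cite{D2}. If $M=M_1\#M_2$, then each $\pi_1(M_i)$ is free, and we denote its rank by $k_i$.

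\begin{proposition}\label{prop:vanish}
Let $M=M_1\#M_2$, and suppose that $k_i$ of the loops lie in $M_i$ for $i=1,2$. Assume that $b_2^+(M_1)>0$ and $w|_{M_1}\neq0$. Assume also that either $w|_{M_2}\neq0$, or $b_2^+(M_2)=0$ and $k_2>0$. Then $q_M(w;\gamma_1,\dots,\gamma_k)=0$.
\end{proposition}
\begin{proof}
Fix generic metrics on $M_1$ and $M_2$. Take a sequence of generic metrics on $M$ which converge to them as the neck is pinched. If the invariant is nonzero, each metric of the sequence has a connection in $\cM(P_w)\cap V_1\cap\dots\cap V_k$. A subsequence converges, away from the neck and from $j_i$ bubble points in $M_i$, to ASD connections $A_i$ on bundles $P_i$ over $M_i$ (see \cite[Section 9.3]{DK}). Here $w_2(P_i)=w|_{M_i}$ and $p_1(P_1)+p_1(P_2)=p+4j$ for some $j\geq j_1+j_2$. By \eqref{eq:dim},
\begin{equation}\label{eq:sum}
k=d(P_1)+d(P_2)+3+8j.
\end{equation}

Lemma~\ref{lem:generic} applies to $A_1$. This connection lies in at least $k_1-j_1$ of the sets $V_i$, so $d(P_1)\geq k_1-j_1$. We claim that
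\[
d(P_2)+3>k_2-j_2.
\]
If $b_2^+(M_2)>0$, then $w|_{M_2}\neq0$, and the same argument gives $d(P_2)\geq k_2-j_2$. If $b_2^+(M_2)=0$, then $d(P_2)+3=-2p_1(P_2)+3k_2$ with $p_1(P_2)\leq0$. This exceeds $k_2$ when $k_2>0$. When $k_2=0$, we have $w|_{M_2}\neq0$, so $A_2$ is not flat and $p_1(P_2)<0$. This proves the claim.

Now \eqref{eq:sum} gives $k>k-j+8j$, a contradiction.
\end{proof}

We next recall how moduli spaces behave along $\RP^3$. Up to isomorphism, $\RP^3$ has one flat connection $\rho$ with $w_2\neq0$. Its holonomy is $\mathrm{diag}(1,-1,-1)$, its stabilizer is $O(2)$, and it is nondegenerate.

Let $W$ be a compact oriented $4$-manifold, possibly disconnected. Suppose that $M$ is obtained from $W$ by identifying $m$ pairs of boundary components, each a copy of $\RP^3$. Let $\widehat W$ be $W$ with round cylindrical ends attached, and let $M(T)$ be $M$ with necks of length $T$. For a finite energy ASD connection $A$ on $\widehat W$, let $p_1(A)\leq0$ be its Chern-Weil integral, let $\Gamma_A$ be its stabilizer, and let
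\[
\ind A=\dim H_A^1-\dim H_A^0-\dim H_A^2
\]
be the index of its deformation complex. If $A$ is asymptotic to $\rho$ on every end, the identifications of its flat limits form a copy of $O(2)^m$. The following is the standard index, compactness and gluing theory for nondegenerate flat limits.

\begin{theorem}[{cf.~Donaldson \cite[Chapters 3 and 4]{D3}, Morgan-Mrowka-Ruberman \cite{MMR}}]\label{thm:glue}
Let $P$ be a bundle over $M$ such that $w_2(P)$ is nonzero on each of the $m$ hypersurfaces. Let $A$ be a finite energy ASD connection on $\widehat W$ with $w_2=w_2(P)|_W$.\\
$(1)$ $A$ is asymptotic to $\rho$ on every end, and
\[
\ind A=-2p_1(A)-3(1-b_1(M)+b_2^+(M))-m.
\]
$(2)$ Suppose that there are only finitely many such $A$ with $p_1(A)\geq p_1(P)$. Suppose also that each of them satisfies $p_1(A)=p_1(P)$ and $H_A^1=H_A^2=0$, and that $\Gamma_A$ acts freely on $O(2)^m$. Then for large $T$, the moduli space $\cM(P)$ of $M(T)$ is compact and regular, and the moduli spaces with the same $w_2$ and larger $p_1$ are empty. Gluing identifies $\cM(P)$ with the union, over these $A$, of those components of $O(2)^m/\Gamma_A$ which yield the bundle $P$. The universal bundle over such a component is the one obtained by clutching with the gluing parameters.
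\end{theorem}

In the situation of (2), the moduli space persists under a small perturbation to a generic metric. It can therefore be used to compute invariants.

\begin{remark}\label{rem:flip}
An element of $O(2)\setminus SO(2)$ defines a gauge transformation over $\RP^3$ which does not lift to $SU(2)$. Indeed, its lifts at a point anticommute with the lifts of the holonomy of $\rho$. The obstruction to lifting is thus the generator of $H^1(\RP^3;\Z_2)$. Consequently, moving one gluing parameter to the other component of $O(2)$ changes $w_2$ of the glued bundle by the class of a projective plane in that hypersurface. It does not change $p_1$.
\end{remark}

Finally, we need the degree zero Donaldson invariant of $E(n)$.

\begin{theorem}[{Fintushel-Stern \cite{FS2}, Kronheimer-Mrowka \cite{KM}, cf.~Friedman \cite{Fr}}]\label{thm:En}
Let $n\geq2$, and let $v\in H^2(E(n);\Z_2)$ satisfy $v\cdot F=1$ and $\cP(v)\equiv-3n\pmod4$. For a generic metric, the zero-dimensional moduli space with $w_2=v$ and $p_1=-3n$ has an odd number of points.
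\end{theorem}
Indeed, the Donaldson series of $E(n)$ at a class $\alpha$ is $\exp(\alpha^2/2)\sinh^{n-2}(F\cdot\alpha)$. The series for $v$ is therefore $\pm\exp(\alpha^2/2)\cosh^{n-2}(F\cdot\alpha)$, and the signed count of points is its constant term $\pm1$.

\section{Computations of the invariants}\label{sec:comp}
In this section we compute the invariant of $Z=Z_{n,k}$ and prove irreducibility. We put $X=E(n)$ and keep the notation of Section~\ref{sec:sum}. The fiber $F$ lies in $Q$, so it defines a class in both $X$ and $Z$.

Fix metrics on $\widehat Q$ and $\widehat N$ which are generic on a compact set. Since $Q$ is simply connected and $b_2^+(Q)>0$, every finite energy ASD connection on $\widehat Q$ with $w_2\neq0$ has trivial stabilizer and $H^2_A=0$. On $\widehat N$, every non-flat finite energy ASD connection has $H^2_A=0$, including the reducible ones. See \cite[Section 4.3]{DK} for these generic metrics theorems, whose proofs apply equally with cylindrical ends.

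Let $A$ be a connection on $\widehat Q$ and $B$ a connection on $\widehat N$, both finite energy, ASD and asymptotic to $\rho$. Applying Theorem~\ref{thm:glue}.(1) to $Z$, and to a union of two copies of $N$, we get
\begin{equation}\label{eq:ind}
\ind A=-2\bigl(p_1(A)-(k-3n)\bigr),\qquad \ind B+1=-2p_1(B)-1.
\end{equation}
For a class $v_Q\in H^2(Q;\Z_2)$ which is nonzero on every boundary component, let $\cM_Q(v_Q)$ be the moduli space on $\widehat Q$ with $w_2=v_Q$ and $p_1=k-3n$. It is regular and zero-dimensional. It is also compact, since a loss of energy would give a connection of negative index. Hence it is a finite set.

\begin{lemma}\label{lem:Q}
Let $v\in H^2(X;\Z_2)$ satisfy $v\cdot F=v\cdot S_1=\dots=v\cdot S_{2k}=1$ and $\cP(v)\equiv-3n\pmod4$. Then $\cM_Q(v|_Q)$ has an odd number of points.
\end{lemma}
\begin{proof}
We first consider a finite energy ASD connection $B$ on $\widehat N$ with $w_2\neq0$. It is not flat, because $N$ is simply connected. By \eqref{eq:ind}, $-2p_1(B)$ is then a positive integer, so $\ind B+1\geq0$. Equality holds exactly when $p_1(B)=-\frac12$.

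In the case of equality, $B$ is reducible, since $H_B^2=0$ and the index is negative. Reducible ASD connections on the negative definite manifold $\widehat N$ are the sums $\R\oplus L$, where $L$ is a complex line bundle determined up to duality. If $L$ has degree $a$ on the zero section, then $p_1=-a^2/2$. So there is exactly one connection $B_0$ with $w_2\neq0$ and $p_1=-\frac12$. Its stabilizer is $SO(2)$, and $H^1_{B_0}=H^2_{B_0}=0$.

We apply Theorem~\ref{thm:glue} to $W=Q\sqcup N_1\sqcup\dots\sqcup N_{2k}$ and the bundle over $X$ with $w_2=v$ and $p_1=-3n$. Let $(A,B_1,\dots,B_{2k})$ be a finite energy ASD connection on $\widehat W$ with $w_2=v|_W$ and total $p_1$ at least $-3n$. By \eqref{eq:ind},
\[
\ind A+\sum_{i=1}^{2k}(\ind B_i+1)=-2\Bigl(p_1(A)+\sum_{i=1}^{2k}p_1(B_i)+3n\Bigr)\leq0.
\]
Every term on the left is nonnegative, so all of them vanish. Thus $A\in\cM_Q(v|_Q)$, each $B_i$ equals $B_0$, and the hypotheses of Theorem~\ref{thm:glue}.(2) hold.

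For each $A$, the space of gluing parameters $O(2)^{2k}/SO(2)^{2k}$ has $2^{2k}$ points. By Remark~\ref{rem:flip} and Lemma~\ref{lem:top}.(3), the classes $w_2$ of the glued bundles run once through all extensions of $v|_Q$ to $X$. Exactly one of them is $v$. Hence $\cM_Q(v|_Q)$ is in bijection with the moduli space of $X$, and Theorem~\ref{thm:En} completes the proof.
\end{proof}

We define subsets of $H^2(Z;\Z_2)$ by
\begin{align*}
\cA&=\{w \mid w\cdot F=w\cdot R_1=\dots=w\cdot R_k=1\},\\
\cG&=\{w\in\cA \mid \cP(w)\equiv k-3n \pmod 4\}.
\end{align*}
Since $b_2^+(Z)=2n-1$, the invariant $q_Z$ is defined for every $w\in\cG$.

\begin{lemma}\label{lem:Z}
$(1)$ The set $\cA$ is nonempty. For $w\in\cA$, exactly one of $w$ and $w+F$ lies in $\cG$. If $w\in\cG$, then $w+R_j\in\cG$ for every $j$.\\
$(2)$ If $w\in\cG$ and the loops $\gamma_1,\dots,\gamma_k$ form a basis of $H_1(Z;\Z_2)$, then $q_Z(w;\gamma_1,\dots,\gamma_k)=1$.
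\end{lemma}
\begin{proof}
(1) The classes $S_i$ are independent in $H^2(X;\Z_2)$ by Lemma~\ref{lem:top}.(3). The class $F$ is not in their span, because the section meets $F$ once and misses the spheres. So some class on $X$ evaluates to $1$ on $F$ and on every $S_i$. By Lemma~\ref{lem:top}.(4), its restriction to $Q$ extends to an element of $\cA$.

Let $w\in\cA$. Then $\cP(w+F)=\cP(w)+2$, so at most one of $w$ and $w+F$ lies in $\cG$. Choose $v\in H^2(X;\Z_2)$ with $v|_Q=w|_Q$. It satisfies $v\cdot F=v\cdot S_i=1$. We have $\cP(v)\equiv v\cdot w_2(X)\equiv n\pmod2$ and $\cP(v+F)=\cP(v)+2$. After possibly replacing $(v,w)$ by $(v+F,w+F)$, we may therefore assume $\cP(v)\equiv-3n\pmod4$.

By Lemma~\ref{lem:Q}, there is a connection $A\in\cM_Q(w|_Q)$. Clutching its flat limits with parameters in $O(2)^k$ gives bundles over $Z$ with $p_1=k-3n$. By Remark~\ref{rem:flip} and Lemma~\ref{lem:top}.(4), the $2^k$ components of $O(2)^k$ realize each class of $w+\langle R_1,\dots,R_k\rangle$ exactly once as $w_2$. All these classes thus lie in $\cG$. This proves (1). It also shows that $\cM_Q(w|_Q)$ has an odd number of points for every $w\in\cG$.

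(2) We apply Theorem~\ref{thm:glue} to $W=Q$ and the bundle $P_w$, which has $p_1=k-3n$. By \eqref{eq:ind}, a connection on $\widehat Q$ with larger $p_1$ would have negative index, so there is none. Hence for long necks, $\cM(P_w)$ is a disjoint union of tori $SO(2)^k$, one for each point of $\cM_Q(w|_Q)$.

Let $C_j$ be the $j$-th circle factor of such a torus. Over $C_j\times\gamma_i$, the universal bundle is clutched by a loop in $SO(3)$ at each point of $\gamma_i\cap Y_j$. This loop is a full turn about a fixed axis, so it generates $\pi_1(SO(3))$. Therefore
\[
\langle u_i,C_j\rangle=\langle w_2(\mathbb{P}),C_j\times\gamma_i\rangle=\gamma_i\cdot Y_j\pmod2.
\]
This matrix is invertible by Lemma~\ref{lem:top}.(1). Thus $u_1,\dots,u_k$ form a basis of the first mod $2$ cohomology of the torus, and their product evaluates to $1$ on it. The number of tori is odd, so (2) follows.
\end{proof}

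To use Proposition~\ref{prop:vanish}, we need a class in $\cG$ which is nonzero on both summands of a given connected sum.

\begin{lemma}\label{lem:algebra}
Let $H^2(Z;\Z_2)=U\oplus U'$ be an orthogonal decomposition with $U\neq0$ and $U'\neq0$. Then $\cG$ is not contained in $U\cup U'$.
\end{lemma}
\begin{proof}
Let $I$ be the span of $F,R_1,\dots,R_k$. These surfaces are disjoint, and each can be pushed off itself. So the intersection form vanishes on $I$. The space $H^2(Z;\Z_2)$ has dimension $12n-2-2k$. Since $k\leq3n-2$,
\[
\dim I^\perp\geq12n-3-3k>6n-1-k=\tfrac12\dim H^2(Z;\Z_2).
\]
Hence the form does not vanish on $I^\perp$. The set $\cA$ is a coset of $I^\perp$, and $\cG$ is half of it by Lemma~\ref{lem:Z}.(1). In particular, $\cG$ has more than two elements.

We claim that every class $y$ orthogonal to $\cG$ lies in $I$. Fix $w\in\cG$, and define $\varphi\colon I^\perp\to\Z_2$ by $\cP(w+x)=\cP(w)+2\varphi(x)$. This is well defined by Lemma~\ref{lem:Z}.(1), and
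\[
\varphi(x+x')=\varphi(x)+\varphi(x')+x\cdot x'.
\]
So $\varphi$ is not additive. For every $x\in I^\perp$ we have $w+x+\varphi(x)F\in\cG$, and hence $y\cdot x=\varphi(x)(y\cdot F)$. The left side is additive in $x$, which forces $y\cdot F=0$. Thus $y$ is orthogonal to $I^\perp$, and the claim follows.

Now suppose that $\cG\subset U\cup U'$. Write $R_1=r+r'$ with $r\in U$ and $r'\in U'$, and assume first that both are nonzero. If $w\in\cG\cap U$, then $w+R_1\in\cG$ has the nonzero component $r'$, so its other component vanishes and $w=r$. Similarly, $w\in\cG\cap U'$ implies $w=r'$. Then $\cG$ has at most two elements, a contradiction.

By symmetry, we may thus assume $R_1\in U$. Every $w\in\cG$ satisfies $w\cdot R_1=1$, so $w\notin U'$ and hence $\cG\subset U$. The claim gives $U'\subset I$. This is impossible, since the form is nondegenerate on $U'$ and vanishes on $I$.
\end{proof}

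We can now prove the main theorem.

\begin{theorem}\label{thm:main}
For $n\geq2$ and $1\leq k\leq3n-2$, the smooth $4$-manifold $Z_{n,k}$ is irreducible. Its fundamental group is free of rank $k$, and
\[
e=12n-4k,\qquad\sigma=-8n+2k,\qquad 2e+3\sigma=-2k.
\]
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:homeo}, it remains to prove irreducibility. Suppose that $Z=M_1\#M_2$, where neither summand is a homotopy sphere. We may assume $b_2^+(M_1)>0$. Choose $k_i$ disjoint loops in $M_i$ which form a basis of $H_1(M_i;\Z_2)$. Together they form a basis $\gamma_1,\dots,\gamma_k$ of $H_1(Z;\Z_2)$.

If $b_2(M_2)>0$, Lemma~\ref{lem:algebra} gives a class $w\in\cG$ which is nonzero on both summands. If $b_2(M_2)=0$, then $k_2>0$, because $M_2$ is not a homotopy sphere. In this case $H^2(M_2;\Z_2)=0$, so any $w\in\cG$ is nonzero on $M_1$. In both cases Proposition~\ref{prop:vanish} gives $q_Z(w;\gamma_1,\dots,\gamma_k)=0$. This contradicts Lemma~\ref{lem:Z}.(2).
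\end{proof}

Theorem~\ref{thm:intro} follows. For (1), take any $n\geq2$ with $3n-2\geq k$. For (2), take $k=3n-2$. For (3), take $k=1$ and use Proposition~\ref{prop:homeo}.(2).

\begin{remark}
(1) $Z_{n,k}$ contains $k$ disjoint copies of $\RP^3$ with connected complement. However, it contains no smoothly embedded nonseparating $3$-sphere, since such a sphere would split off $S^1\times S^3$.\\
(2) If $k$ is odd, then neither $e+\sigma$ nor $e-\sigma$ is divisible by $4$. In this case $Z_{n,k}$ has no almost complex structure for either orientation.
\end{remark}

\section{Toward negative Euler characteristic}
In this section we record a limitation of the construction. Our examples have $e\geq8$, and the following proposition shows that a different choice of $X$ or of the spheres cannot make $e$ negative, as long as their complement is simply connected.

\begin{proposition}
Let $Z$ be a self-sum of $X$, and suppose that $X$ and $Q$ are simply connected. Then $e(Z)\geq2$.
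\end{proposition}
\begin{proof}
By Lemma~\ref{lem:top}.(3), the spheres span a subspace of dimension $2k$ in $H^2(X;\Z_2)$. The intersection form vanishes on this subspace, so $4k\leq b_2(X)$. Hence $e(Z)=2+b_2(X)-4k\geq2$.
\end{proof}

We have not been able to answer the following questions.

\begin{question}
(1) Is there an irreducible closed oriented smooth $4$-manifold with free fundamental group and $e<0$?\\
(2) Is there a sequence of irreducible closed spin $4$-manifolds with free fundamental groups, bounded Euler characteristic and unbounded signature?
\end{question}

\end{document}
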